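\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\sD}{\mathsf D}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Osc}{\operatorname{Osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wick}[1]{{:}#1{:}}
\newenvironment{pf}[1][]{\par\noindent{\bf Proof#1:} }{\hfill$\blacksquare$\par\medskip}

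\begin{document}

\title[Critical scaling limit of stochastic dynamics]{Critical scaling limit of stochastic dynamics in classical continuous systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Brownian particles in dimension one or two with a smooth short-range repulsion and a Kac attraction, at the van der Waals liquid--vapour critical point. There the bulk diffusion coefficient vanishes and the Ornstein--Uhlenbeck description of the density fluctuations breaks down. We prove that the rescaled density converges in law to the stochastic Cahn--Hilliard equation with conservative noise (Model B), Wick renormalized in dimension two. The coefficients are explicit, and the Gibbs measures converge to the $\Phi^4_d$ measure. We assume that the repulsive system has a non-degenerate van der Waals critical point and is strongly mixing near that activity. Both assumptions are verified for steep pair potentials on the line and for a density-dependent repulsion in the plane. The proof rests on a linearization theorem for functions of small Dirichlet energy on configuration space. It replaces the nonlinear Boltzmann--Gibbs principle that a martingale approach would require.
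\end{abstract}

\maketitle

\section{Introduction}

The gradient stochastic dynamics of a classical continuous system moves each particle by a Brownian motion and by the forces of the other particles. It is reversible for the Gibbs measures and conserves the number of particles. On large scales one expects a closed stochastic equation for the density alone.

Away from phase transitions this equation is linear. The problem goes back to Brox \cite{Br80} and Rost \cite{Ro81}. Spohn \cite{Sp86} obtained a generalized Ornstein--Uhlenbeck limit for smooth repulsive potentials at low activity. Grothaus, Kondratiev, Lytvynov and R\"ockner \cite{GKLR03} introduced Dirichlet forms into the problem. For singular potentials at low activity they proved tightness and convergence of the forms on cylinder functions, and they reduced convergence in law to a replacement conjecture. In all these works the bulk diffusion coefficient is the density divided by the compressibility.

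At the liquid--vapour critical point the compressibility is infinite, and this description is void. The theory of dynamic critical phenomena \cite{HH77} predicts that an overdamped fluid is then governed by Model B, the stochastic Cahn--Hilliard equation
\begin{equation}\label{SCH}
\partial_tX=\Delta\big(-\sigma\Delta X+\tau X+\lambda\,\wick{X^3}\big)+\sqrt2\,\dv{\bf W},
\end{equation}
where ${\bf W}$ is a vector-valued space-time white noise. In this paper we derive \eqref{SCH} from the particle dynamics.

Earlier derivations of equations of this kind concern lattice spins with a Kac interaction. For the non-conservative Glauber dynamics see \cite{BPRS93,FR95} in dimension one, \cite{MW17} in dimension two and \cite{GMW23} in dimension three. The two-dimensional Gibbs measures are treated in \cite{HI18}. Giacomin, Lebowitz and Presutti \cite{GLP99} conjectured that the conservative Kawasaki dynamics leads to \eqref{SCH}. The one-dimensional lattice problem is studied in \cite{Ib18,Zh26}, and \cite{Wu25} approaches it through fluctuating hydrodynamics. R\"ockner, Yang and Zhu \cite{RYZ21} solved \eqref{SCH} on the two-dimensional torus and proposed using Dirichlet forms for the lattice limit. We know of no earlier derivation of \eqref{SCH}, or of its invariant measure, from a fluid in the continuum.

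We use the van der Waals setting of \cite{KUH63,LP66}. The particles live on a torus of side $L$ and solve
\begin{equation}\label{SDE}
dx_i=-\nabla_{x_i}H\,dt+a_L\sum_j\nabla J_R(x_i-x_j)\,dt+\sqrt2\,dB_i .
\end{equation}
Here $H$ is a fixed short-range repulsive energy and $J_R$ is a kernel of mass one and range $R=L^{1-d/4}$. The strength $a_L$ approaches its critical value. We magnify deviations of the density by $L/R$ and speed up time by a factor of order $L^4/R^2$. Theorem \ref{main} states that the resulting field converges in law to the solution of \eqref{SCH}.

A fluid differs from a spin system in three respects. First, without the attraction the particles still interact, so the Gibbs measure is not a perturbation of a product measure. Second, the drift of the density contains the virial of the repulsive forces. It must be replaced by the pressure, and the equation appears only at third order in the expansion of the pressure. Third, there is no symmetry between liquid and vapour, and nothing is known about mixing in dense regions, where the repulsive system may freeze.

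We do not expand the drift. By the Hubbard--Stratonovich transformation, the Gibbs measure is a mixture of Gibbs measures $\pi_h$ of the repulsive system in a random external field $h$. We first show that the rescaled field $h$ converges to $\Phi^4_d$, so the whole nonlinearity lies in the law of $h$. Convergence of the Dirichlet forms on cylinder functions then follows as in \cite{GKLR03}, but this gives only an upper bound.

The main step is the matching lower bound. We show that a shift of $h$ can be realized by transporting the particles at the optimal cost. This follows from Theorem \ref{lin}: under $\pi_h$, a function of small Dirichlet energy may be replaced by a linear function of the configuration in its covariances with extensive observables. The virial is then identified by one integration by parts.

Splitting a Dirichlet form along a mixture is an idea from \cite{GOVW09,BB19}. Comparing long jumps of a particle with local motion is familiar from \cite{LY93}. The variational argument for resolvents is that of Mosco convergence \cite{Mo94,KS03}.

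The results of the paper are the following.
\begin{itemize}
\item The density field converges to Model B, in equilibrium and from initial laws of bounded relative entropy (Theorem \ref{main}).
\item The Gibbs measures converge to $\Phi^4_d$, with no mixing assumption at high density (Theorem \ref{static}).
\item The linearization theorem holds with explicit error terms (Theorem \ref{lin}).
\item The assumptions are verified in examples in both dimensions (Theorem \ref{examples}).
\end{itemize}

We do not treat dimension three, singular potentials or infinite volume. For a pure pair repulsion in the plane, our assumptions on the equation of state are not verified; see Remark \ref{disks}.

\section{Gibbs states of the repulsive system}

\subsection{Configuration space and Gibbs measures}

Let $d\in\{1,2\}$, let $L$ be a large integer, and put $\T_L=\R^d/L\mathbb Z^d$ and $\T=\T_1$. A configuration $\gamma$ is a finite subset of $\T_L$. We write $N_A$ for its number of points in $A$ and $N$ for the total number. We also write
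\[
\langle f,\gamma\rangle=\sum_{x\in\gamma}f(x),\qquad D_xF(\gamma)=F(\gamma\cup x)-F(\gamma).
\]
The letter $Q$ runs over the unit cubes centred at integer points, and $B_r(x)$ is an open ball. Constants $c,C>0$ do not depend on $L$. The temperature is absorbed into the energies.

The repulsive energy is $H(\gamma)=\int\Psi(\gamma-x)\,dx$, where $\gamma-x$ is the translate of $\gamma$.
\begin{description}
\item[(R)] ({\it repulsion}) $\Psi$ depends only on the points in $B_{1/2}(0)$, is smooth in their positions, and $\Psi(\emptyset)=0$. Both $\Psi$ and its first derivatives are bounded by a polynomial in $N_{B_{1/2}(0)}$. For disjoint $\gamma,\gamma'$,
\[
H(\gamma\cup\gamma')\ge H(\gamma)+H(\gamma'),\qquad 0\le D_xH\le C(1+N_{B_1(x)}).
\]
\end{description}
After a change of the unit of length, this covers every even pair potential $0\le\phi\in C_0^\infty(\R^d)$. Indeed, take $\Psi=\frac12\sum_{x\ne y}\theta(x)\phi(x-y)$ with a bump function $\theta$ of integral one.

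Fix an activity $z>0$. For a bounded field $h$ and a region $A$, set
\[
Z_A(h)=\sum_{n\ge0}\frac{z^n}{n!}\int_{A^n}e^{\sum_ih(x_i)-H(x_1,\dots,x_n)}\,dx_1\cdots dx_n .
\]
Let $\pi_h$ be the corresponding probability measure on $\T_L$. Let $\pi^\zeta_{\Lambda,h}$ be the Gibbs measure in a box $\Lambda\subset\R^d$ with boundary condition $\zeta$. With $b(x,\gamma)=ze^{h(x)-D_xH(\gamma)}$, these measures satisfy the identity \cite{NZ79}
\begin{equation}\label{GNZ}
\pi_h\Big[\sum_{x\in\gamma}G(x,\gamma\setminus x)\Big]=\int\pi_h\big[b(x,\gamma)G(x,\gamma)\big]\,dx .
\end{equation}
Since $b\le\bar z:=ze^{\|h\|_\infty}$, we have $\pi_h(1+t)^{N_A}\le e^{t\bar z|A|}$ for $t\ge0$, also under any boundary condition. In particular, $N_Q$ and $\sup_{x\in Q}b(x,\cdot)^{-1}$ have bounded moments of all orders.

For disjoint regions, $Z_{A\cup A'}\le Z_AZ_{A'}$, with equality if $\dist(A,A')\ge1$. Hence the pressure $p(u)=\lim_{n\to\infty}n^{-d}\log Z_{[0,n]^d}(u)$ exists for every constant field $u$, and
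\begin{equation}\label{sandwich}
n^dp(u)\le\log Z_{[0,n]^d}(u)\le(n+1)^dp(u),\qquad n>0 .
\end{equation}
The function $p$ is non-negative, non-decreasing and convex. It is also the limit of $p_L(u):=L^{-d}\log Z_{\T_L}(u)$.

\subsection{Mixing and the van der Waals critical point}

Let $\|\cdot\|_A$ denote the total variation distance between marginals on $A$.
\begin{description}
\item[(M)] ({\it strong mixing at the activity $z$}) There are $\eta\in(0,1]$ and $m,C>0$ such that
\[
\|\pi^\zeta_{\Lambda,h}-\pi^{\zeta'}_{\Lambda,h}\|_A\le C(1+|\Lambda|)\,e^{-m\dist(A,\,\zeta\triangle\zeta')}
\]
for all boxes $\Lambda$, Borel sets $A\subset\Lambda$, boundary conditions $\zeta,\zeta'$ and fields with $\|h\|_\infty\le\eta$.
\end{description}
By Lemma \ref{cum} below, (M) implies that $p$ is smooth near $0$. Put
\[
\rho=p'(0),\qquad\chi=p''(0),\qquad\lambda=-p^{(4)}(0)/6 .
\]
\begin{description}
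\item[(C)] ({\it criticality}) We have $p'''(0)=0$, $\lambda>0$, and
\[
p(u)<p(0)+\rho u+\tfrac\chi2u^2\quad(u\ne0),\qquad\limsup_{u\to+\infty}p(u)/u^2<\chi/2 .
\]
\end{description}
Condition (C) is the usual definition of a non-degenerate van der Waals critical point. It says that the mean-field potential $\frac\chi2u^2+\rho u-p(u)$, which belongs to an attraction of strength $1/\chi$, has a unique minimum and that this minimum is quartic.

The following theorem is proved in Appendix \ref{appB}.

\begin{theorem}\label{examples}
In each of the following cases, for all large $K$, conditions {\rm(R)}, {\rm(M)} and {\rm(C)} hold at a suitable activity.

\noindent{\rm(i)} $d=1$ and $H$ is given by the pair potential $K\phi$. Here $\phi$ is smooth, even, positive on an interval $(-r,r)$ with $r<1/4$, and zero elsewhere.

\noindent{\rm(ii)} $d=2$ and $\Psi(\gamma)=K\,\cU(K^{-1}\langle\theta,\gamma\rangle)$, for the bump function $\theta$ and the convex function $\cU$ described in Appendix \ref{appB}.
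\end{theorem}

\begin{remark}\label{disks}
In (ii) the energy is a convex function of the local density, as in \cite{LMP99}, but its range and $K$ stay fixed as $L\to\infty$.

For repulsive pair potentials of finite range, (M) holds whenever $z\int(1-e^{-\phi})\,dx<e$, by \cite{MP22}. The approximate equation of state for hard disks in \cite{He75} puts the critical point at a value of about $2.6$ for this quantity. So we expect (M) and (C) to hold for steep pair potentials in the plane. We have no proof of this and do not use it.
\end{remark}

\subsection{Cumulants and partition functions}

From now on (R), (M) and (C) are assumed. Let $\kappa^h_n$ be the $n$-th cumulant measure of $\pi_h$. Thus $\kappa_n^h(f_1,\dots,f_n)$ is the joint cumulant of the variables $\langle f_i,\gamma\rangle$, and its derivative in $h$ in the direction $g$ is $\kappa^h_{n+1}(f_1,\dots,f_n,g)$.

\begin{lemma}\label{cum}
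Let $\|h\|_\infty\le\eta$.

\noindent{\rm(i)} If the centres of $Q_1,\dots,Q_n$ form a set of diameter $D$, then $|\kappa^h_n|(Q_1\times\dots\times Q_n)\le C_ne^{-c_nD}$.

\noindent{\rm(ii)} The pressure is smooth on $(-\eta,\eta)$, and there $p_L^{(n)}=p^{(n)}+O(e^{-c_nL})$ for $n\ge1$.

\noindent The constants depend only on $\bar z$ and on the constants in {\rm(M)}. Condition {\rm(C)} is not needed.
\end{lemma}

\begin{pf}
(i) We use the maximum norm and may assume that $D$ is large. One of the intervals $(4^{-i-1}D,4^{-i}D]$, $1\le i\le n$, contains no distance from the centre of $Q_1$ to another centre. Call it $(t,4t]$. It splits the cubes into a near group and a far group, both non-empty.

Apply (M) in the cube of side $6t$ around $Q_1$, together with the Cauchy--Schwarz inequality and the moment bounds. Every moment measure of our cubes then differs from the product of its near and far parts by at most $Ce^{-ct}$ in total variation. The cumulant is a polynomial in the moment measures, and it vanishes when they all factorize.

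(ii) We have $p_L^{(n)}(u)=\kappa_n^u(1_Q,1,\dots,1)$. Let $L\le L'\le2L$. By (M), the marginals of the two periodic measures on a cube of side $L/4$ differ by $O(e^{-cL})$. With (i), this gives $p_L^{(n)}-p_{L'}^{(n)}=O(e^{-c_nL})$ uniformly in $|u|\le\eta$.
\end{pf}

Put
\[
\|f\|_*=\sum_Q\sup_Q|f|,\qquad\Osc(h)=\sum_Q\big(\sup_Qh-\inf_Qh\big)^2 .
\]
By translation invariance, each one-point marginal of $\kappa^0_n$ is $p_L^{(n)}(0)\,dx$. Lemma \ref{cum} therefore gives, for $\|h\|_\infty\le\eta$,
\begin{gather}
|\kappa_n^h(f_1,\dots,f_n)|\le C\|f_1\|_*\|f_2\|_\infty\cdots\|f_n\|_\infty,\label{k1}\\
\Big|\kappa^0_n(f_1,\dots,f_n)-p_L^{(n)}(0)\int f_1\cdots f_n\Big|\le C\|f_1\|_*\operatorname{Lip}(f_2\otimes\dots\otimes f_n).\label{k2}
\end{gather}
Define $\cP(h)=\log\pi_0\big[e^{\langle h,\gamma\rangle}\big]-\rho\int h$ and $\omega(u)=\min(u^2,u^4)$.

\begin{proposition}\label{expansion}
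Let $h$ be continuous on $\T_L$.

\noindent{\rm(i)} There is a translation invariant quadratic form $q$ with $|q|\le C\Osc$ such that, if $\|h\|_\infty\le\eta$,
\[
\cP(h)=\frac\chi2\int h^2-\frac\lambda4\int h^4+q(h)+O\Big(\|h\|_\infty\Osc(h)+\int|h|^5+e^{-cL}\Big).
\]
{\rm(ii)} Without any restriction on the size of $h$,
\[
\cP(h)\le\int\Big(\frac\chi2h^2-c\,\omega(h)\Big)+C\Osc(h)+C .
\]
\end{proposition}

\begin{pf}
(i) Expand $t\mapsto\cP(th)$ to fourth order. By Lemma \ref{cum}(i), the remainder is at most
\[
C\sum_Q\sup_Q|h|^5\le C\int|h|^5+C\|h\|_\infty^3\Osc(h).
\]
For $n=2,3,4$ we use the elementary bound
\[
\Big|t_1\cdots t_n-\frac1n\sum_it_i^n\Big|\le C\max_i|t_i|^{n-2}\max_{i,j}|t_i-t_j|^2
\]
with $t_i=h(x_i)$. We estimate $|h(x_i)-h(x_j)|$ along a chain of unit cubes and integrate against $|\kappa_n^0|$. This gives
\[
\Big|\kappa^0_n(h,\dots,h)-p_L^{(n)}(0)\int h^n\Big|\le C\|h\|_\infty^{n-2}\Osc(h).
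\]
Let $2q(h)$ be this difference for $n=2$, and apply Lemma \ref{cum}(ii).

(ii) By (C) there is $c_0>0$ with $p(u)-p(0)-\rho u\le\frac\chi2u^2-3c_0\omega(u)$ for all $u$. Let $\bar h$ be the truncation of $h$ at $\pm\eta'$. If $\eta'$ is small, then (i) and Taylor's formula for $p$ give
\begin{equation}\label{trunc}
\log\frac{Z_{\T_L}(\bar h)}{Z_{\T_L}(0)}\le\int\big(p(\bar h)-p(0)+c_0\omega(h)\big)+C\Osc(h)+C .
\end{equation}
Divide the torus into equal cubes $B$ of side $n\in[n_0,2n_0]$. Call $B$ bad if $\sup_B|h|>\eta'$. Let $A$ be the union of the other cubes, and let $B^-\subset B$ be the concentric cube of side $n-2$. Then
\[
Z_{\T_L}(h)\le Z_A(\bar h)\prod_{B\text{ bad}}Z_B(h),\qquad Z_{\T_L}(\bar h)\ge Z_A(\bar h)\prod_{B\text{ bad}}Z_{B^-}(\bar h).
\]
Let $o_B$ be the oscillation of $h$ on $B$. Since $p$ is convex with at most quadratic growth, its slope at $u$ is at most $C(1+|u|)$. So \eqref{sandwich} yields
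\[
\log\frac{Z_B(h)}{Z_{B^-}(\bar h)}\le(n+1)^dp\big(\sup_Bh\big)-(n-2)^dp\big(\inf_B\bar h\big)\le\int_B\Big(p(h)-p(\bar h)+\frac Cn(1+h^2)\Big)+C_no_B^2 .
\]
On a bad cube, either $o_B>\eta'/2$ or $|h|\ge\eta'/2$ throughout. In both cases $1+h^2\le C(\omega(h)+o_B^2)$, with $C$ independent of $n$. For large $n_0$, the term with $C/n$ is thus at most $c_0\omega(h)+Co_B^2$. Sum over the bad cubes, use $\sum_Bo_B^2\le C_n\Osc(h)$, and add \eqref{trunc}.
\end{pf}

\section{The limit Dirichlet form and its stochastic dynamics}\label{limit}

Fix $\sigma>0$ and $\tau\in\R$. Let $(e_k)_{k\in2\pi\mathbb Z^d}$ be the real trigonometric basis of $L^2(\T)$, and let $H^s$ be the Sobolev spaces on $\T$. Let $\xi=(\xi_k)$ be independent standard Gaussian variables under $\PP$. Define
\[
\cC(k)=\frac1{1+\sigma|k|^2},\qquad Y=\sum_k\cC(k)^{1/2}\xi_ke_k,\qquad V=\int_\T\Big(\frac\lambda4\wick{Y^4}+\frac{\tau-1}2\wick{Y^2}\Big).
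\]
Wick powers are taken with respect to the covariance of the field, in both dimensions. By Nelson's estimate \cite[Chapter V]{Si74}, $w:=e^{-V}/\EE e^{-V}$ has moments of all orders. The $\Phi^4_d$ measure $\nu$ is the law of $Y$ under $w\PP$. We identify functions of $Y$ with functions of $\xi$.

Let $\partial_k=\cC(k)^{-1/2}\partial/\partial\xi_k$ be the derivative in the direction $e_k$, and put
\[
\sD F=(|k|\partial_kF)_{k\ne0},\qquad\cE(F)=\int|\sD F|^2\,d\nu .
\]
Let $\mathcal W$ be the set of bounded measurable $F$ with $\cE(F)<\infty$. Here we require that, for each $k\neq0$, $F$ has a locally square integrable weak derivative on almost every line in the direction $e_k$. A cylinder function is a $C_b^\infty$ function of finitely many coordinates $\langle e_k,Y\rangle$.

On almost every coordinate line $V$ is a polynomial, so $w$ is positive and continuous there. Hence $\cE$ is closable on cylinder functions. We denote its closure by $(\cE,D(\cE))$ and the corresponding Markov semigroup by $(P_t)$.

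We call the associated diffusion \cite{AR91,RYZ21} the {\it stochastic Cahn--Hilliard process}. By Gaussian integration by parts, for trigonometric polynomials $f$,
\[
\langle f,X(t)\rangle-\langle f,X(0)\rangle-\int_0^t\big\langle\Delta f,\,-\sigma\Delta X+\tau X+\lambda\wick{X^3}\big\rangle(s)\,ds
\]
is a martingale with quadratic variation $2t\|\nabla f\|_2^2$. This is the weak form of \eqref{SCH}.

We need to know that the weak and the strong Sobolev space agree. Related uniqueness results are in \cite{RYZ21} and, for the non-conservative equation, in \cite{Na26}.

\begin{lemma}\label{WH}
$\mathcal W\subset D(\cE)$, and the two definitions of $\cE$ agree on $\mathcal W$.
\end{lemma}

\begin{pf}
Let $V^{(n)}$ be defined like $V$, using only the modes $|k|\le2^n$. Put $\Delta_0=V^{(0)}$ and $\Delta_n=V^{(n)}-V^{(n-1)}$. The standard second moment bound for Wick powers and hypercontractivity \cite{Si74} give, for every finite $s$,
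\[
\|\Delta_n\|_{L^s(\PP)}\le C_s2^{-n/2},\qquad\|\sD\Delta_n\|_{L^s(\PP)}\le C_s4^n .
\]
Choose a smooth $0\le\theta\le1$ which equals $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. For $M\ge1$ set
\[
\beta_M=\prod_{n\ge0}\theta\big(2^{n/4}\Delta_n/M\big).
\]
The $n$-th factor is locally constant and equal to $1$ outside an event of probability at most $C_sM^{-s}2^{-ns/4}$. By H\"older's inequality with large $s$, its gradient has $L^4(\PP)$-norm at most $CM^{-1}2^{-n}$. So the partial products converge in $L^4(\PP)$ together with their gradients. It follows that $\beta_M\in D(\cE)\cap\mathcal W$ and that $\beta_M\to1$ in $D(\cE)$ as $M\to\infty$. Moreover, on $\{\beta_M\ne0\}$ we have $|V|\le CM$ and $\beta_{2M}=1$.

Let $F\in\mathcal W$. Since $w$ is bounded below on $\{\beta_M\neq0\}$, we have $|\sD(\beta_MF)|\in L^2(\PP)$. Condition $\beta_MF$ on finitely many coordinates and smooth it with the Ornstein--Uhlenbeck semigroup. This gives uniformly bounded cylinder functions $G_n$ which converge to $\beta_MF$ in $L^2(\PP)$ together with their gradients.

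Since $w$ is bounded above on $\{\beta_{2M}\ne0\}$, the functions $\beta_{2M}G_n\in D(\cE)$ converge to $\beta_MF$ in the norm of $\cE$ and of $L^2(\nu)$. Finally, $\beta_MF\to F$ in the same norms, by dominated convergence.
\end{pf}

\section{Scaling of the stochastic dynamics and of the Gibbs measures}

\subsection{The scaled process}

Let $0\le J\in C_0^\infty(\R^d)$ be radial, with $\int J=1$ and $\hat J\ge0$. Set $\sigma=\frac\chi{2d}\int|x|^2J(x)\,dx$.

\medskip\noindent{\bf Space and time.} Define
\[
\delta=L^{-d/4},\qquad R=\delta L,\qquad J_R=R^{-d}J(\cdot/R),\qquad\Theta_L=\frac{\chi^2L^2}{\rho\,\delta^2}.
\]
We shall often use $L^d=\delta^{-4}$, $L^{-1}\le\delta^2$ and $R^{-1}\le\delta$.

\medskip\noindent{\bf Strength of the attraction.} For fixed $\tau\in\R$ put
\[
\frac1{a_L}=\chi+\delta^2(\tau-3\lambda\mathfrak c_L),\qquad\mathfrak c_L=\sum_{k\in2\pi\mathbb Z^d}\frac{\hat J(\delta k)}{\hat J(\delta k)+\chi\delta^{-2}(1-\hat J(\delta k))}.
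\]
The constant $\mathfrak c_L$ is bounded for $d=1$ and of order $\log L$ for $d=2$.

\medskip\noindent{\bf Gibbs measure.} Let $\mu_L$ be the probability measure proportional to
\[
\exp\Big(\frac{a_L}2\iint J_R(x-y)\,(\gamma-\rho)(dx)\,(\gamma-\rho)(dy)\Big)\,\pi_0(d\gamma),
\]
where $\gamma-\rho$ is the signed measure $\sum_{x\in\gamma}\varepsilon_x-\rho\,dx$. This is the grand canonical Gibbs measure for $H$ plus the pair potential $-a_LJ_R$, at activity $z\exp(\frac12a_LJ_R(0)-a_L\rho)$. The proof of Theorem \ref{static} shows that it is normalizable for large $L$. It is reversible for the solution $\gamma(t)$ of \eqref{SDE}.

\medskip\noindent{\bf Scaled process.} For $f\in C^\infty(\T)$ set
\[
\langle f,X_L(\gamma)\rangle=\frac1{\chi\delta L^d}\,\langle f(\cdot/L),\gamma-\rho\rangle,\qquad X_L(t)=X_L(\gamma(\Theta_Lt)).
\]
The Dirichlet form of the accelerated dynamics is
\[
\cE_L(F)=\Theta_L\int\sum_{x\in\gamma}|\nabla_xF|^2\,d\mu_L .
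\]
Its domain consists of the $F\in L^2(\mu_L)$ which are in $H^1$ for each particle number and have finite energy. Its semigroup is denoted by $(P^L_t)$.

\begin{theorem}\label{main}
Let $d\in\{1,2\}$ and $\tau\in\R$, and assume {\rm(R)}, {\rm(M)} and {\rm(C)}.

\noindent{\rm(i)} If $\gamma(0)$ has law $\mu_L$, then, as $L\to\infty$, $X_L(\cdot)$ converges in law on $C([0,\infty),H^{-3})$ to the stochastic Cahn--Hilliard process with initial law $\nu$.

\noindent{\rm(ii)} More generally, let the laws of $\gamma(0)$ have uniformly integrable densities with respect to $\mu_L$, for example bounded relative entropy. Suppose that $X_L(0)$ converges in law to $\nu_0$. Then $\nu_0\ll\nu$, and $X_L(\cdot)$ converges in law to the stochastic Cahn--Hilliard process with initial law $\nu_0$.
\end{theorem}

In the plane, a range $R$ thus corresponds to a length $R^2$, density fluctuations of size $R^{-1}$ and a time of order $R^6$. The critical attraction exceeds its mean-field value by an amount of order $R^{-2}\log R$. The proof of Theorem \ref{main} is completed in Section \ref{law}.

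\subsection{Convergence of the Gibbs measures}

Let $h$ be the centred Gaussian field with covariance $a_LJ_R$. The exponential in the definition of $\mu_L$ is the expectation of $e^{\langle h,\gamma-\rho\rangle}$. Hence $\mu_L$ is the mixture of the measures $\pi_h$, where the Gaussian law of $h$ is weighted by $e^{\cP(h)}$.

The field $\delta^{-1}h(L\,\cdot)$ has Fourier variances $a_L\delta^2\hat J(\delta k)$. We remove a mass term from this Gaussian measure and realize all fields on the space of $\xi$:
\begin{gather*}
\cC_L(k)=\frac{\hat J(\delta k)}{\hat J(\delta k)+(a_L\delta^2)^{-1}(1-\hat J(\delta k))},\qquad Y_L=\sum_k\cC_L(k)^{1/2}\xi_ke_k,\qquad h=\delta Y_L(\cdot/L),\\
V_L=\frac12\Big(\frac1{a_L\delta^2}-1\Big)\int_\T Y_L^2-\cP(h)+\mathsf k_L,\qquad w_L=\frac{e^{-V_L}}{\EE e^{-V_L}} .
\end{gather*}
The constant $\mathsf k_L$ is chosen below. Then $\mu_L$ is the $\gamma$-marginal of
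\[
\mathbb M_L(d\xi,d\gamma)=w_L(\xi)\,\PP(d\xi)\,\pi_h(d\gamma).
\]
We define the event
\begin{equation}\label{good}
\cG_L=\big\{\|h\|_\infty\le\delta^{7/8},\ \|\nabla h\|_\infty\le\delta^{-1/8}L^{-1}\big\}.
\end{equation}
On it, $\|\nabla h\|_\infty\le\delta^{15/8}$.

\begin{theorem}\label{static}
As $L\to\infty$ the following hold.

\noindent{\rm(i)} $\PP(\cG_L)\to1$ and $w_L\to w$ in $L^1(\PP)$.

\noindent{\rm(ii)} Fix $k$ and $t>0$, and let $\xi_k$ vary in $[-t,t]$ with the other coordinates fixed. This segment lies in $\cG_L$ with probability tending to one, and the supremum of $|w_L-w|$ over it tends to zero in probability.

\noindent{\rm(iii)} $\|X_L-Y\|_{H^{-2}}\to0$ in $\mathbb M_L$-probability. In particular, the law of $X_L$ under $\mu_L$ converges to $\nu$.
\end{theorem}

\begin{pf}
Let $\mathsf l=\log(1/\delta)$. The function $\hat J$ is a Schwartz function and $1-\hat J(k)\ge c\min(|k|^2,1)$. Therefore, for every $n$,
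\begin{equation}\label{CL}
\cC_L(k)\to\cC(k),\qquad\cC_L(k)\le C_n(1+|k|^2)^{-1}(1+\delta|k|)^{-n}.
\end{equation}
So $\delta^j\nabla^jY_L$ has pointwise variance $O(\mathsf l)$ for each $j$. By Sobolev embedding on cubes of side $\delta$, the expected suprema of $Y_L$ and $\delta\nabla Y_L$ are $O(\delta^{-\epsilon})$ for every $\epsilon>0$. Gaussian concentration gives, for large $L$,
\begin{equation}\label{badprob}
\PP(\cG_L^c)\le\exp(-\delta^{-1/8}).
\end{equation}
The same holds with the thresholds in \eqref{good} halved. This proves the claims about $\cG_L$.

Again by Sobolev embedding, $\Osc(h)\le C\mathcal Q(h)$, where $\mathcal Q(h)=\int(|\nabla h|^2+|\nabla^2h|^2)$. Both $\mathcal Q(h)$ and $q(h)$ have the form $\sum_kq_k\xi_k^2$ with
\[
|q_k|\le CR^{-2}\big(|k|^2+L^{-2}|k|^4\big)\cC_L(k)\le C\delta^2(1+\delta|k|)^{-3}.
\]
Hence $\sum_k|q_k|\le C$ and $\max_k|q_k|\to0$. Both forms thus have bounded exponential moments of each order as $L\to\infty$, and their variances tend to zero.

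Let $V_L^0$ be defined like $V$, with $Y_L$ and its own Wick ordering. By \eqref{CL} and dominated convergence in the chaos expansion, $V_L^0\to V$ in $L^2(\PP)$. Adding an independent Gaussian field to $Y_L$ produces a field with covariance $C(1-\Delta)^{-1}$, and $V_L^0$ is the conditional expectation of its Wick polynomial. So Jensen's inequality and Nelson's estimate show that $e^{-V_L^0}$ is bounded in every $L^s(\PP)$.

The Wick constant $\mathfrak c_L'=\sum_k\cC_L(k)$ of $Y_L$ equals $\mathfrak c_L+O(\delta^2\mathsf l^2)$. We choose
\[
\mathsf k_L=\tfrac{3\lambda}4\mathfrak c_L'^2-\tfrac{\tau-1}2\mathfrak c_L'+\EE q(h)=O(\mathsf l^2).
\]
On $\cG_L$ we have $\|h\|_\infty\Osc(h)\le C\delta^{5/8}$ and $\int|h|^5\le\delta^{3/8}$. Also $\int h^2=\delta^{-2}\int Y_L^2$ and $\int h^4=\int Y_L^4$. Proposition \ref{expansion}(i) now gives
\begin{equation}\label{VL}
V_L=V_L^0-\big(q(h)-\EE q(h)\big)+O(\delta^{3/8})\quad\text{on }\cG_L .
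\end{equation}
Everywhere, Proposition \ref{expansion}(ii) gives
\[
V_L\ge\int\big(c\,\omega(h)-C\delta^2\mathsf l\,h^2\big)-C\mathcal Q(h)-C\mathsf l^2\ge-C\mathsf l^2-C\mathcal Q(h).
\]
By \eqref{badprob} and the Cauchy--Schwarz inequality, $\EE[e^{-V_L};\cG_L^c]\to0$. By \eqref{VL}, $e^{-V_L}1_{\cG_L}$ is bounded in $L^2(\PP)$ and converges to $e^{-V}$ in probability. This proves (i).

The variable $V_L^0-q(h)+\EE q(h)-V$ is a polynomial of degree at most four in $\xi_k$ and tends to zero in $L^2(\PP)$. So its coefficients tend to zero in $L^2(\PP)$, and (ii) follows from \eqref{VL}.

For (iii), let $f_L=f(\cdot/L)$ with $\|f\|_\infty\le2$. On $\cG_L$, \eqref{k1} and \eqref{k2} give
\[
\kappa_1^h(f_L)=\rho\int f_L+\chi\int f_Lh+O(L^d\delta^{7/4}),\qquad\kappa_2^h(f_L,f_L)\le CL^d .
\]
Thus $\pi_h\big[\langle f,X_L-Y_L\rangle^2\big]\le C\delta^{3/2}$. Take $f=e_k$ and sum with the weights $(1+|k|^2)^{-2}$. Since $Y_L\to Y$ in $H^{-2}$ in $\PP$-probability, (iii) follows from (i).
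\end{pf}

\section{Convergence of Dirichlet forms}

\subsection{Linearization of functions of small energy}

Put $\cD_h(F)=\pi_h\big[\sum_{x\in\gamma}|\nabla_xF|^2\big]$. In the next theorem, $G=\sum_jG_j$ is a sum over the integer points of $\T_L$. Each $G_j$ depends only on the particles in $B_2(j)$, and
\[
|G_j|\le A(1+N_{B_2(j)})^{n_1}
\]
for some $A>0$ and a fixed $n_1$.

\begin{theorem}\label{lin}
Let $\|h\|_\infty\le\eta$, $|F|\le1$ and $\cD:=\cD_h(F)<\infty$. There is a smooth function $\psi$ on $\T_L$ with
\begin{equation}\label{psi}
\|\nabla\psi\|_*\le CL^{d/2}\cD^{1/2},\qquad\|\psi\|_*\le CL^{d/2}(1+L\cD^{1/2}),
\end{equation}
such that, for every $G$ as above, every integer $\ell\in[L^{1/2},L/10]$ and every $\epsilon>0$,
\[
\big|\Cov_{\pi_h}\big(F-\langle\psi,\cdot\rangle,\,G\big)\big|\le C_\epsilon L^\epsilon A\,\big(\ell L^{d/2}\cD^{1/2}+(L/\ell)^d\big).
\]
\end{theorem}

\begin{remark}
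The proof uses only (R) and (M). It writes $G$ as a divergence for the birth-and-death structure and moves the particle that is born to a distance of order $\ell$. At that distance the effect of the particle on $F$ can be replaced by its mean, which defines $\psi$.
\end{remark}

\begin{pf}[ of Theorem \ref{lin}]
We write $E$ for expectation under $\pi_h$, and $\lesssim$ for an inequality up to a factor $C_\epsilon L^\epsilon$, for every $\epsilon>0$.

{\it Step 1: the function $\psi$.} Let $\psi_0(y)=E[D_yF]$. By the Cauchy--Schwarz inequality and \eqref{GNZ},
\begin{equation}\label{gradpsi}
\int|\nabla\psi_0|^2\le\int E[b(y,\cdot)^{-1}]\,E\big[b(y,\gamma)|\nabla_yF(\gamma\cup y)|^2\big]\,dy\le C\cD .
\end{equation}
For a union $B$ of unit cubes, put
\[
M_B=\frac1{|B|}\sum_{y\in\gamma\cap B}b(y,\gamma\setminus y)^{-1}-1 .
\]
If $I$ does not depend on the particles in $B$, then \eqref{GNZ} gives
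\begin{equation}\label{adj}
E\Big[I\,\frac1{|B|}\int_BD_yF\,dy\Big]=E[I\,F\,M_B].
\end{equation}
Each $M_Q$ has bounded moments and has conditional mean zero given the particles outside $Q$. So $M_Q$ and $M_{Q'}$ are orthogonal when $\dist(Q,Q')>1$, and $\|M_B\|_2\le C|B|^{-1/2}$.

Taking $B=\T_L$ and $I=1$, we see that the mean of $\psi_0$ is $O(L^{-d/2})$. Let $\psi$ be the convolution of $\psi_0$ with a fixed smooth mollifier. Then \eqref{psi} follows from \eqref{gradpsi} and the Poincar\'e inequality on $\T_L$. We also have $\|\psi-\psi_0\|_2\le C\cD^{1/2}$ and $|\psi|\le2$.

{\it Step 2: $G$ as a divergence.} Let $\Lambda_j$ be the cube of side $(\log L)^2$ centred at $j$, and let $E_j$ be the conditional expectation given the particles outside it. By (M), $E_jG_j-EG_j=O(AL^{-n})$ uniformly, for every $n$.

Apply the Poincar\'e inequality of Lemma \ref{gap} and the Riesz representation theorem for each boundary condition. We obtain $u_j(x,\gamma)$, vanishing for $x\notin\Lambda_j$ and depending only on the particles within distance $1$ of $\Lambda_j$, such that
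\begin{equation}\label{rep}
E\big[F'(G_j-E_jG_j)\big]=\int E[b\,u_j\,D_xF']\,dx,\qquad\int E[b\,u_j^2]\,dx\lesssim A^2 .
\end{equation}
This holds in particular for $F'=F-\langle\psi,\cdot\rangle$. So, up to an error $O(AL^{-n})$, the covariance in the theorem equals
\begin{equation}\label{target}
\sum_j\int E\big[b\,u_j\,(D_xF-\psi(x))\big]\,dx .
\end{equation}

Divide the torus into boxes $B$ which are unions of unit cubes and have sides in $[\ell,2\ell]$. Let $B'$ be the translate of $B$ by $4\ell$ in the first coordinate direction. For $j\in B$ we decompose
\[
D_xF-\psi(x)=\Upsilon_B(x,\gamma)+\big(\bar D_BF-E\bar D_BF\big)+\big(E\bar D_BF-\psi(x)\big),
\]
where
\[
\bar D_BF=\frac1{|B'|}\int_{B'}D_yF\,dy,\qquad\Upsilon_B(x,\gamma)=\frac1{|B'|}\int_{B'}\big(F(\gamma\cup x)-F(\gamma\cup y)\big)\,dy .
\]

{\it Step 3: the first and third terms.} Let $B^*$ be the smallest box containing the $\ell$-neighbourhoods of $B$ and $B'$. These boxes have bounded overlap. The Poincar\'e inequality on $B^*$ gives, for almost every $\gamma$,
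\[
\sum_B\int_{B^*}\Upsilon_B(x,\gamma)^2\,dx\le C\ell^2\int_{\T_L}|\nabla_xF(\gamma\cup x)|^2\,dx .
\]
By the moment bounds, $\inf_xb(x,\gamma)\ge L^{-\epsilon}$ outside an event of probability $O(L^{-n})$, for every $n$. On that event we use $|\Upsilon_B|\le2$, and off it we use \eqref{GNZ}. Hence
\[
\sum_B\int_{B^*}E[\Upsilon_B^2]\,dx\lesssim\ell^2\cD+L^{-d}.
\]
Each point lies in at most $C(\log L)^{2d}$ of the cubes $\Lambda_j$, and $b\le\bar z$. By the Cauchy--Schwarz inequality and \eqref{rep}, the contribution of $\Upsilon_B$ to \eqref{target} is $\lesssim A(\ell L^{d/2}\cD^{1/2}+1)$.

The number $E\bar D_BF$ is the mean of $\psi_0$ over $B'$. So the same argument, with \eqref{gradpsi}, bounds the contribution of the third term by $\lesssim A\ell L^{d/2}\cD^{1/2}$.

{\it Step 4: the second term.} Put $I_j=\int b\,u_j\,dx$, so that $\|I_j\|_2\lesssim A$. For $j\in B$ this variable does not depend on the particles in $B'$. By \eqref{adj}, the contribution of the second term is
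\[
\sum_BE\Big[F\,M_{B'}\sum_{j\in B}(I_j-EI_j)\Big].
\]
By (M) and inequality \eqref{ibr}, $\Cov(I_i,I_j)=O(A^2L^{-n})$ when $|i-j|>10(\log L)^2$. So the inner sum has $L^2$-norm $\lesssim A\ell^{d/2}$. Since $\|M_{B'}\|_2\le C\ell^{-d/2}$, each box contributes $\lesssim A$. There are at most $(L/\ell)^d$ boxes.
\end{pf}

\subsection{The cost of shifting the field}

For bounded $F$ put $\tilde F(\xi)=\pi_h[F]$. For fixed $k$ and large $L$, this is a smooth function of $\xi_k$. We write
\[
\partial_k^L\tilde F:=\cC_L(k)^{-1/2}\frac{\partial\tilde F}{\partial\xi_k}=\Cov_{\pi_h}\big(F,\langle\delta e_k(\cdot/L),\cdot\rangle\big).
\]

\begin{proposition}\label{transport}
Let $\mathcal K$ be a finite set of non-zero modes. On $\cG_L$, for all $F$ with $|F|\le1$,
\[
\Big(\sum_{k\in\mathcal K}|k|^2|\partial_k^L\tilde F|^2\Big)^{1/2}\le(1+C_{\mathcal K}\delta^{1/10})\big(\Theta_L\cD_h(F)\big)^{1/2}+C_{\mathcal K}\delta^{1/10}.
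\]
\end{proposition}

\begin{pf}
Let $\mathsf e=(\Theta_L\cD_h(F))^{1/2}$, which we may assume finite. Then $L\cD_h(F)^{1/2}\le C\delta\mathsf e$. Take $f$ in the span of $(e_k)_{k\in\mathcal K}$ with $\|\nabla f\|_2=1$, and set
\[
g=-\delta\,(\Delta f)(\cdot/L),\qquad v=\frac\chi\rho\,\delta L\,(\nabla f)(\cdot/L).
\]
Then $-\rho\dv v=\chi g$. By duality it suffices to bound $\Cov_{\pi_h}(F,\langle g,\cdot\rangle)$, uniformly in $f$.

Integration by parts gives
\begin{equation}\label{ibp}
\pi_h\Big[\sum_{x\in\gamma}v(x)\cdot\nabla_xF\Big]=\pi_h[FS],\qquad S=\sum_{x\in\gamma}\big(v(x)\cdot\nabla_xH-\dv v(x)-v(x)\cdot\nabla h(x)\big).
\end{equation}
In particular $\pi_h[S]=0$. By \eqref{k1},
\[
\kappa_1^h(|v|^2)=(\rho+O(\delta^{7/8}))\int|v|^2=(1+O(\delta^{7/8}))\,\Theta_L .
\]
So the left side of \eqref{ibp} is at most $(1+C\delta^{7/8})\mathsf e$ in absolute value. It remains to estimate $\Cov_{\pi_h}(F,G)$ for $G=\langle g,\cdot\rangle-S$.

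Translation invariance of $H$ gives
\[
\sum_{y\in\gamma}v(y)\cdot\nabla_yH=\int\Big(\sum_{y\in\gamma}(v(y)-v(x))\cdot\nabla_y\Psi(\gamma-x)+\dv v(x)\,\Psi(\gamma-x)\Big)dx .
\]
We have $\|g\|_\infty+\|\nabla v\|_\infty\le C\delta$, and $\|v\cdot\nabla h\|_\infty\le C\delta^{7/8}$ by \eqref{good}. Splitting the sums and the integral into unit cubes, we see that Theorem \ref{lin} applies to $G$ with $A=C\delta^{7/8}$. With $\ell=\lfloor\delta^{1/4}L\rfloor$ it gives
\[
\big|\Cov_{\pi_h}(F-\langle\psi,\cdot\rangle,G)\big|\le C_\epsilon L^\epsilon\big(\delta^{1/8}\mathsf e+\delta^{3/8}\big).
\]
For the linear function, \eqref{ibp} yields the exact formula
\[
\Cov_{\pi_h}(\langle\psi,\cdot\rangle,G)=\kappa_2^h(\psi,g)-\kappa_1^h(v\cdot\nabla\psi).
\]
By \eqref{k1} and \eqref{psi},
\[
\kappa_1^h(v\cdot\nabla\psi)=\rho\int v\cdot\nabla\psi+O(\delta^{7/8}\mathsf e)=\chi\int\psi g+O(\delta^{7/8}\mathsf e).
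\]
Next we expand in $h$:
\[
\kappa_2^h(\psi,g)=\kappa_2^0(\psi,g)+\kappa_3^0(\psi,g,h)+O\big(\|\psi\|_*\|g\|_\infty\|h\|_\infty^2\big).
\]
Apply \eqref{k2} to the first two terms. The leading part of the second one is exponentially small because $p'''(0)=0$. Since $\|\nabla g\|_\infty\le C\delta^3$ and $\|\nabla h\|_\infty\le\delta^{15/8}$, we obtain
\[
\kappa_2^h(\psi,g)=\chi\int\psi g+O(\delta^{11/4}\|\psi\|_*)=\chi\int\psi g+O\big(\delta^{3/4}(1+\mathsf e)\big).
\]
The terms $\chi\int\psi g$ cancel. For small $\epsilon$, all the errors are at most $C\delta^{1/10}(1+\mathsf e)$.
\end{pf}

\subsection{Convergence of forms and semigroups}

Let $F_L$ be uniformly bounded functions of $\gamma$, and let $F$ be a bounded function of $\xi$. We write $F_L\Rightarrow F$ if
\[
\int|F_L(\gamma)-F(\xi)|^2\,d\mathbb M_L\to0 .
\]
This convergence is preserved by sums and products, and it implies $\mu_L[F_L]\to\nu[F]$. By Theorem \ref{static}, $\Phi(X_L)\Rightarrow\Phi$ for every cylinder function $\Phi$.

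\begin{theorem}\label{mosco}
{\rm(i)} For each cylinder function $\Phi$ there are $\Phi_L\Rightarrow\Phi$ with $\cE_L(\Phi_L)\to\cE(\Phi)$.

\noindent{\rm(ii)} Let $F_L$ be uniformly bounded with $\sup_L\cE_L(F_L)<\infty$. Suppose that $\tilde F_L\to F$ weak-$*$ in $L^\infty(\PP)$, possibly along a subsequence. Then $F\in D(\cE)$ and $\cE(F)\le\liminf\cE_L(F_L)$ along that subsequence.

\noindent{\rm(iii)} If $F_L\Rightarrow F$, then $P_t^LF_L\Rightarrow P_tF$ for every $t\ge0$.
\end{theorem}

\begin{pf}
(i) Write $\Phi=\varphi(\langle f_1,Y\rangle,\dots,\langle f_n,Y\rangle)$ and put $\Phi_L=\Phi(X_L)1_{\{N\le2\rho L^d\}}$. The indicator has zero gradient and tends to $1$ in probability. Hence
\[
\cE_L(\Phi_L)=\sum_{i,j}\mu_L\Big[1_{\{N\le2\rho L^d\}}\,\partial_i\varphi\,\partial_j\varphi\,\Big(\int\nabla f_i\cdot\nabla f_j+\frac{\chi\delta}\rho\langle\nabla f_i\cdot\nabla f_j,X_L\rangle\Big)\Big].
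\]
The integrand is uniformly bounded, so Theorem \ref{static}(iii) gives the claim.

(ii) We may assume that $|F_L|\le1$ and that $\cE_L(F_L)$ converges. Put $\Xi_{L,k}=1_{\cG_L}w_L^{1/2}\partial_k^L\tilde F_L$. Since $\cE_L(F_L)=\Theta_L\EE[w_L\cD_h(F_L)]$, Proposition \ref{transport} gives
\[
\limsup_L\sum_{k\in\mathcal K}|k|^2\,\EE\,\Xi_{L,k}^2\le\lim_L\cE_L(F_L)
\]
for every finite $\mathcal K$. Along a subsequence, each $\Xi_{L,k}$ converges weakly in $L^2(\PP)$ to a limit $w^{1/2}\Xi_k$, and
\[
\sum_k|k|^2\,\nu[\Xi_k^2]\le\lim_L\cE_L(F_L).
\]
By Lemma \ref{WH}, it remains to show that $\Xi_k$ is the weak derivative $\partial_kF$.

Fix $k$ and $t$, and let $\xi'$ denote the coordinates other than $\xi_k$. Use Theorem \ref{static}(ii), a further subsequence and Egorov's theorem. We find a set $\Omega$ of values of $\xi'$, of probability arbitrarily close to one, with three properties. The set $\Omega\times[-t,t]$ lies in $\cG_L$ for large $L$. On it, $w$ lies between two positive constants. On it, $w_L\to w$ uniformly.

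Let $\beta(\xi')$ be bounded and vanish off $\Omega$, and let $\varphi\in C_0^\infty(-t,t)$. For large $L$,
\[
\cC_L(k)^{1/2}\iint\beta\,\varphi\,w_L^{-1/2}\,\Xi_{L,k}\,d\xi_k\,\PP(d\xi')=-\iint\beta\,\varphi'\,\tilde F_L\,d\xi_k\,\PP(d\xi').
\]
Both sides pass to the limit, and this identifies $\Xi_k$ with $\partial_kF$.

(iii) For $\alpha>0$, let $U_L=\int_0^\infty e^{-\alpha t}P_t^LF_L\,dt$. These functions are uniformly bounded, and $U_L$ minimizes
\[
\mathcal I_L(U)=\cE_L(U)+\alpha\mu_L[U^2]-2\mu_L[UF_L].
\]
In particular their energies are bounded. Define $U$ and $\mathcal I$ in the same way from $\cE$ and $F$.

Let $U^*$ be a weak-$*$ limit point of $\tilde U_L$. Along the corresponding subsequence, Theorem \ref{static}(i) and Jensen's inequality give
\[
\liminf\mu_L[U_L^2]\ge\nu[(U^*)^2],\qquad\mu_L[U_LF_L]\to\nu[U^*F].
\]
Together with (ii), this shows $\liminf\mathcal I_L(U_L)\ge\mathcal I(U)$. For a cylinder function $\Phi$, the quadratic structure of $\mathcal I_L$ and (i) then give
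\[
\limsup_L\,\alpha\mu_L\big[(U_L-\Phi_L)^2\big]\le\limsup_L\big(\mathcal I_L(\Phi_L)-\mathcal I_L(U_L)\big)\le\mathcal I(\Phi)-\mathcal I(U).
\]
Letting $\Phi\to U$ in $D(\cE)$, we obtain $U_L\Rightarrow U$.

Thus all powers of the resolvents converge. Since $(1+s/n)^{-n}\to e^{-s}$ uniformly in $s\ge0$, the spectral theorem gives the claim for the semigroups.
\end{pf}

\section{Convergence in law}\label{law}

\subsection{Tightness}

\begin{proposition}\label{tight}
Under the assumptions of Theorem \ref{main}, the laws of $X_L(\cdot)$ are tight on $C([0,\infty),H^{-3})$.
\end{proposition}

\begin{pf}
By uniform integrability of the initial densities, it suffices to consider the stationary process. The event $\{N\le2\rho L^d\}$ is invariant and its probability tends to one, so we may condition on it. The conditioned process is still stationary and reversible.

As in \cite{GKLR03}, we use the Lyons--Zheng decomposition \cite{LZ88}. On a finite time interval, the increments of $\langle e_k,X_L(t)\rangle$ are half-sums of increments of a forward and a backward martingale. The quadratic variation of each grows at the rate
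\[
\frac2{\rho L^d}\big\langle|\nabla e_k|^2(\cdot/L),\gamma\big\rangle\le C|k|^2 .
\]
By the Burkholder--Davis--Gundy inequality, $\langle e_k,X_L(t)-X_L(s)\rangle$ has fourth moment at most $C|k|^4|t-s|^2$. Since $\sum_k|k|^2(1+|k|^2)^{-5/2}<\infty$, the fourth moment of $\|X_L(t)-X_L(s)\|_{H^{-5/2}}$ is at most $C|t-s|^2$.

The initial values are tight in $H^{-2}$ by Theorem \ref{static}(iii). Kolmogorov's criterion and the compactness of the embedding $H^{-5/2}\subset H^{-3}$ finish the proof.
\end{pf}

\subsection{Identification of the limit}

\begin{pf}[ of Theorem \ref{main}]
Let $0=t_0<t_1<\dots<t_n$, and let $\Phi_0,\dots,\Phi_n$ be cylinder functions. Put
\[
F_L=\Phi_0(X_L)\,P^L_{t_1}\Big(\Phi_1(X_L)\,P^L_{t_2-t_1}\big(\cdots\Phi_n(X_L)\big)\Big),
\]
and define $F$ in the same way with $P_t$. By the Markov property, the integral of $F_L$ against the initial law is the expectation of $\prod_i\Phi_i(X_L(t_i))$. Repeated use of Theorem \ref{mosco}(iii) gives $F_L\Rightarrow F$. In particular $\mu_L[F_L]\to\nu[F]$. With Proposition \ref{tight}, this proves (i).

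For (ii), let $\mathsf f_L$ be the initial densities. By uniform integrability there are $\epsilon_n\to0$ such that $\nu_0[\Phi]\le n\nu[\Phi]+\epsilon_n$ for all continuous $0\le\Phi\le1$. Hence $\nu_0\ll\nu$.

Choose a cylinder function $\Phi$ close to $F$ in $L^2(\nu)$, with a fixed uniform bound. Then $\Phi$ is also close to $F$ in $L^1(\nu_0)$. For large $L$, $\Phi(X_L)$ is close to $F_L$ in $L^2(\mu_L)$, and hence in $L^1(\mathsf f_L\mu_L)$. Since $\mu_L[\mathsf f_L\Phi(X_L)]\to\nu_0[\Phi]$, we conclude that $\mu_L[\mathsf f_LF_L]\to\nu_0[F]$.
\end{pf}

\begin{appendix}

\section{A Poincar\'e inequality for births and deaths}

We use Ibragimov's inequality \cite{Ib62}. Suppose that the conditional law on a $\sigma$-algebra $\mathcal F_1$, given $\mathcal F_2$, is always within $\epsilon$ of the unconditional law in total variation. Then, for $\mathcal F_i$-measurable $F_i$,
\begin{equation}\label{ibr}
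|\Cov(F_1,F_2)|\le2\sqrt\epsilon\,\|F_1\|_2\|F_2\|_2 .
\end{equation}
The next lemma is a crude version of the bisection argument of \cite{BCC02}.

\begin{lemma}\label{gap}
Assume {\rm(R)} and {\rm(M)}. For all boxes $\Lambda$, all $\zeta$ and all $\|h\|_\infty\le\eta$, the measure $\pi=\pi^\zeta_{\Lambda,h}$ satisfies
\[
\Var_\pi(F)\le C(1+\operatorname{diam}\Lambda)^C\int_\Lambda\pi\big[b(x,\cdot)|D_xF|^2\big]\,dx .
\]
\end{lemma}

\begin{pf}
We first prove the inequality with the constant $e^{\bar z|\Lambda|}$. Let $\mathfrak p(x_1,\dots,x_n)/n!$ be the density of $\pi$ on $n$-particle configurations. For $i\le n$ we have $\mathfrak p(x_1,\dots,x_n)\le\bar z^{\,n-i}\mathfrak p(x_1,\dots,x_i)$. Also,
\[
\big(F(x_1,\dots,x_n)-F(\emptyset)\big)^2\le n\sum_{i\le n}|D_{x_i}F(x_1,\dots,x_{i-1})|^2 .
\]
Integrate, and use $\sum_{n\ge i}(\bar z|\Lambda|)^{n-i}/(n-1)!\le e^{\bar z|\Lambda|}/(i-1)!$. This settles boxes of bounded size.

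Now let the longest side $n$ of $\Lambda$ be large. Cover $\Lambda$ by two boxes $\Lambda_1,\Lambda_2$ in which that side is reduced to $2n/3$. Let $E_i$ be the conditional expectation given the particles outside $\Lambda_i$. The sets $\Lambda\setminus\Lambda_1$ and $\Lambda\setminus\Lambda_2$ are at distance $n/3$. By (M) and \eqref{ibr}, $\|E_1E_2\|\le1/2$ on functions of mean zero. Hence $\|E_1+E_2\|\le3/2$ there, that is,
\[
\Var_\pi(F)\le2\pi\big[(F-E_1F)^2\big]+2\pi\big[(F-E_2F)^2\big].
\]
So the Poincar\'e constant of $\Lambda$, uniformly in the boundary condition, is at most four times the larger of those of $\Lambda_1$ and $\Lambda_2$. After $O(\log n)$ steps all boxes have bounded size.
\end{pf}

\section{Existence of critical points}\label{appB}

Both parts of Theorem \ref{examples} follow from a stability statement.

\begin{lemma}\label{stab}
Let $(H_K,z_K)$ satisfy {\rm(R)}, and let {\rm(M)} hold at the activities $z_Ke^u$ for $|u|\le u_0$. Suppose that positive multiples $p_K$ of the pressures converge pointwise to a smooth function $p_\infty$, and that:

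\noindent{\rm(a)} the first five derivatives of $p_K$ are bounded on $[-u_0,u_0]$, uniformly in $K$;

\noindent{\rm(b)} $p_\infty''$ attains its global maximum only at $0$, and $p_\infty^{(4)}(0)<0$;

\noindent{\rm(c)} for some $c_1<p_\infty''(0)/2$ and some $u_1$, we have $p_K(u)\le c_1u^2$ for $u\ge u_1$ and all large $K$.

\noindent Then there are $u_K\to0$ such that {\rm(C)} holds at the activity $z_Ke^{u_K}$ for large $K$.
\end{lemma}

\begin{pf}
By (a), $p_K\to p_\infty$ in $C^4[-u_0,u_0]$. So $p_K^{(4)}<0$ on a fixed neighbourhood of $0$, and $p_K'''$ has a zero $u_K\to0$ there. In that neighbourhood the strict inequality in (C) follows from Taylor's formula. On compact sets outside it, the inequality follows from (b) and the locally uniform convergence of convex functions. For large positive $u$ we use (c), and for large negative $u$ we use $0\le p_K(u)\le p_K(0)$.
\end{pf}

\begin{pf}[ of Theorem \ref{examples}(i)]
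Take independent samples with boundary conditions $\zeta$ and $\zeta'$. Given everything outside a unit interval in $\Lambda$, that interval is empty in both samples with probability at least $e^{-2\bar z}$. Suppose that on each side where the boundary conditions differ, such a common empty interval separates the difference from $A$. Exchanging the two samples inside the outermost such intervals preserves their joint law. Therefore
\[
\|\pi^\zeta_{\Lambda,h}-\pi^{\zeta'}_{\Lambda,h}\|_A\le2(1-e^{-2\bar z})^{\dist(A,\zeta\triangle\zeta')-2}.
\]
So (M) holds at every activity, uniformly in $K$, and Lemma \ref{cum} gives (a).

By \eqref{sandwich} and monotone convergence, $p_K$ decreases to the pressure of hard rods of length $r$. This pressure is determined by $p_\infty e^{rp_\infty}=ze^u$. With $\varrho=p_\infty'$ one has $p_\infty''=\varrho(1-r\varrho)^2$, which has a unique and non-degenerate maximum at $r\varrho=1/3$. So (b) holds for $z=e^{1/2}/(2r)$.

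Let $m_0$ be the minimum of $\phi$ on $[-r/2,r/2]$. Then $n$ particles in an interval of length $r/2$ have energy at least $Km_0n(n-1)/2$. By \eqref{sandwich},
\[
p_K(u)\le z+\frac2r\Big(u+\frac{u^2}{2Km_0}\Big),\qquad u\ge0,
\]
which gives (c).
\end{pf}

For part (ii), choose an even function $0\le\theta\in C_0^\infty(B_{1/2}(0))$ with $\int\theta=1$ and $\|\theta\|_\infty|B_1(0)|\le5$. Choose a smooth convex $\cU$ on $[0,\infty)$ with the following properties:
\begin{itemize}
\item $\cU=0$ on $[0,1]$;
\item $\cU''(r)\le\frac12+\frac{r-1}{10}$ for $r\ge1$, with equality on $[1.01,8]$;
\item $\cU''$ is non-decreasing on $[8,\infty)$ and constant on $[9,\infty)$;
\item on $[1,1.01]$, the function $1/r+\cU''(r)$ has a unique minimum point $r_c$, which is interior and non-degenerate.
\end{itemize}
The last property can be arranged by the choice of $\cU''$ on $[1,1.01]$. The minimum at $r_c$ is less than $1$, while $1/r+\cU''(r)\ge1$ for $r\notin[1,1.01]$. So the minimum is global.

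We take the activity $Kz$ with $z=r_ce^{\cU'(r_c)}<1.02$. Since $\cU'(r)\ge\frac12(r-1.01)$, we also have
\begin{equation}\label{Uineq}
\cU''\le0.501+\tfrac15\,\cU' .
\end{equation}

\begin{pf}[ of Theorem \ref{examples}(ii)]
Condition (R) holds because $\cU$ is convex, $\cU(0)=0$, and $\cU''$ is bounded. Let $p_K$ be the pressure divided by $K$, and let
\[
p_\infty(u)=\sup_{r>0}\big\{r(u+\log z)-r\log r+r-\cU(r)\big\}.
\]
On the torus, Jensen's inequality gives $H\ge KL^d\,\cU(N/(KL^d))$, and hence $p_K\le p_\infty$. The Gibbs variational inequality with a Poisson trial state of intensity $Kr$ gives $\liminf p_K\ge p_\infty$. At the maximizing $r$ we have $p_\infty''=(1/r+\cU''(r))^{-1}$. This proves (b). It also proves (c), because $p_\infty''(\infty)\le1/1.2<p''_\infty(0)$.

It remains to prove (M) and (a). We use difference estimates for birth-and-death dynamics, in the spirit of the Glauber calculus of \cite{Du21}. We work on the torus or in a box with any boundary condition, and with fields such that $ze^{\|h\|_\infty}\le1.05$.

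Put $r(s)=K^{-1}\sum_{x\in\gamma}\theta(x-s)$, boundary points included. Then
\begin{gather*}
D_yH\ge\int\theta(y-s)\,\cU'(r(s))\,ds,\\
0\le D_xD_yH\le\frac1K\int\theta(x-s)\theta(y-s)\Big(\cU''(r(s))+\frac CK\Big)ds .
\end{gather*}
We have $|D_xb(y,\gamma)|\le1.05\,Ke^{-D_yH}D_xD_yH$. Using \eqref{Uineq} and $te^{-t}\le1/e$, we get for large $K$
\begin{equation}\label{dob}
\int|D_xb(y,\gamma)|\,dy\le1.05\,\big(0.501+C/K+1/e\big)\le0.95 .
\end{equation}
For a finite set $I$, write $D_I=\prod_{x\in I}D_x$. The derivatives of $\cU$ of order at least two are bounded, so $|D_Ib(y,\gamma)|\le C_{|I|}K^{1-|I|}$. This difference vanishes unless $I\subset B_1(y)$.

Consider the generator
\[
\mathcal LU(\gamma)=\int b(y,\gamma)D_yU(\gamma)\,dy+\sum_{y\in\gamma}\big(U(\gamma\setminus y)-U(\gamma)\big).
\]
It is reversible for the Gibbs measure $\pi$, by \eqref{GNZ}. Fix a set $A$ and $\epsilon>0$ with $0.95e^\epsilon<1$, and define
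\[
[F]_n=K^n\sup_{\gamma,\ |X|=n}|D_XF(\gamma)|\exp\Big(\epsilon\max_{x\in X}\dist(x,A)\Big).
\]
For bounded $F$ and $\alpha>0$, the function $U=(\alpha-\mathcal L)^{-1}F$ is bounded. For $|X|=n$, the Leibniz rule gives
\[
(\alpha+n-\mathcal L)D_XU=D_XF+\sum_{\emptyset\ne I\subset X}\int D_Ib(y,\gamma)\,D_{X\setminus I}D_yU(\gamma\cup I)\,dy .
\]
By the maximum principle and \eqref{dob},
\[
n[U]_n\le[F]_n+0.95e^\epsilon n[U]_n+C_n\sum_{1\le i<n}[U]_i .
\]
By induction, $[U]_n\le C_n\max_{1\le i\le n}[F]_i$, uniformly in $\alpha$, $K$ and the volume.

The process reaches the empty configuration in finite expected time. So $U-\pi[F]/\alpha$ converges pointwise as $\alpha\to0$ to a solution of $-\mathcal LU=F-\pi[F]$, and this solution obeys the same bounds. For a second Gibbs measure $\pi'$ with birth rate $b'$, stationarity gives
\begin{equation}\label{pert}
\pi'[F]-\pi[F]=\pi'\Big[\int(b'-b)(y,\cdot)\,D_yU\,dy\Big].
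\end{equation}

Let $F$ depend only on the particles in $A$, and let $\pi'$ have the boundary condition $\zeta'$. Then $b'-b$ is bounded by $CK$ and vanishes at distance more than $1$ from $\zeta\triangle\zeta'$. So \eqref{pert} gives (M), with a constant depending on $K$.

Finally, work on the torus with a constant field $u$, and let $\pi_t$ have birth rate $(1+t)b$. Take $A=B_1(0)$ and $F_0=b(0,\cdot)/K$. All the seminorms $[F_0]_n$ are bounded uniformly in $K$. By \eqref{pert},
\[
\pi_t[F_0]=\pi_0[F_0]+t\,\pi_t[F_1],\qquad F_1=\int b(y,\cdot)D_yU\,dy .
\]
By the Leibniz rule, $\|F_1\|_\infty$ and all the $[F_1]_n$, with $\epsilon$ replaced by $\epsilon/2$, are bounded uniformly in $K$ and $L$. Iterating, we find that every Taylor coefficient of $t\mapsto\pi_t[F_0]$ at $0$ is uniformly bounded. By \eqref{GNZ}, $(1+t)\pi_t[F_0]$ is the particle density at the field $u+\log(1+t)$, divided by $K$. Letting $L\to\infty$ gives (a), and Lemma \ref{stab} applies.
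\end{pf}

\end{appendix}

\end{document}
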